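# Moments of the Riemann zeta function and the statistics of its zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without assuming the Riemann hypothesis, that the random matrix conjectures for the moments of $|\zeta(\frac12+it)|$ imply the corresponding conjectures for the zeros. If the shifted moments with small positive exponents have their predicted asymptotics, with a saving of any power of $\log T$, then the GUE hypothesis holds for correlations of all orders. If the Keating–Snaith conjecture holds for small positive exponents, with unspecified lower order terms, then all but a proportion $(\log T)^{-1/10+o(1)}$ of the zeros are simple and on the critical line.

**Contents**

1. Introduction
2. Extrapolation in the moment exponent
3. Shifted moments of characteristic polynomials
4. Proof of Theorem 1.5
5. Proofs of Proposition 1.8 and Theorem 1.7

## 1. Introduction

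### 1.1 Background and motivation

This paper concerns the relation between the two main predictions of random matrix theory for the Riemann zeta function. The GUE hypothesis, which goes back to Montgomery [19], describes the zeros. The conjecture of Keating and Snaith [13], refined in [7, 8], describes the moments. We ask whether the second prediction contains the first.

**Problem 1.1.** *Suppose that the moments of $|\zeta|$ on the critical line, with positive exponents and no mollifier, behave as random matrix theory predicts. Does it follow that almost all zeros are simple and on the critical line, and that their local statistics are those of the GUE?*

We answer both questions positively when the moment conjectures are taken with real exponents and with error terms. Our two theorems are implications between conjectures; we do not prove the conjectures themselves.

The moment conjectures are known to imply the Lindelöf hypothesis [23, Chapter 13], and joint moments with derivatives have been used to produce large gaps between zeros [12]. To our knowledge, the conclusions of Problem 1.1 have so far required hypotheses of a different kind.

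- Farmer [10] showed that asymptotics for moments with arbitrarily long mollifiers put almost all zeros on the line. Bettin and Gonek [2] deduced the Riemann hypothesis from such estimates.
- Conrey and Snaith [9] derived the correlations of the zeros from the Riemann hypothesis and the ratios conjecture, in which $\zeta$ also appears in the denominator. Rodgers [20] proved a result in the opposite direction.
- Goldston, Lee, Schettler and Suriajaya [11] showed that the pair correlation conjecture alone forces almost all zeros to be simple and on the line.

Unconditional methods, such as those of [17, 6] and their successors, give a positive proportion of such zeros.

There are two obstacles in Problem 1.1. First, integer moments cannot be expected to identify the GUE. Rodgers and Vallabhaneni [21] showed that an ensemble with all spacings in a lattice has the same shifted integer moments of any fixed order as a large Haar unitary matrix.

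Second, the leading term of a positive moment does not see typical heights. By Selberg's central limit theorem, $|\zeta(\frac12+it)|\le(\log T)^{o(1)}$ for almost all $t\in[T,2T]$, and these $t$ contribute negligibly to every fixed positive moment. Yet they are the heights that govern the statistics of the zeros. We overcome both obstacles by extrapolating in the exponent, and this is why we need error terms.

Throughout, $\ell=\log T$, the height $t$ is uniform on $[T,2T]$, and $\mathbb E_T$ is the corresponding average. The nontrivial zeros $\rho=\beta+i\gamma$ are listed with multiplicity. We call a zero *exceptional* if it is multiple or off the critical line. We write $\mathcal N(T)$ for the number of zeros with $0<\gamma\le T$, and $\mathcal N^*(T)$ for the number of exceptional ones. With $G$ the Barnes function, we set
$$
a(k)=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{n\ge0}\binom{k+n-1}{n}^2p^{-n},\qquad g(k)=\frac{G(1+k)^2}{G(1+2k)}.
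$$
The function $a$ is entire, and $g$ is holomorphic for $\operatorname{Re}k>-\frac12$. Both are $1+O(k^2)$ near $k=0$.

### 1.2 Shifted moments and the sine process

**Definition 1.2.** The sine process is the determinantal point process on $\mathbb R$ with kernel $\mathsf K(x,y)=\frac{\sin\pi(x-y)}{\pi(x-y)}$.

Let $\Lambda_N(z)=\det(\mathbf I-z\mathbf U)$, where $\mathbf U$ is Haar distributed in $\mathrm U(N)$. Fix real shifts $x_0=0,x_1,\dots,x_m$. For $\mathbf k=(k_0,\dots,k_m)$, write $k=k_0+\dots+k_m$ and
$$
F_N(\mathbf k)=N^{-k^2}\,\mathbb E\Big[\prod_{j=0}^m\big|\Lambda_N(e^{2\pi ix_j/N})\big|^{2k_j}\Big].
$$
We need to know that the limit of $F_N$ is analytic at the origin.

**Proposition 1.3.** *On the polydisc $\{|k_j|<r_m,\ 0\le j\le m\}$, where $r_m=\frac1{8(m+1)}$, the functions $F_N$ converge locally uniformly to a holomorphic function $F$.*

The random matrix prediction for the shifted moments is as follows. See [7] for integer exponents and [3] for the order of magnitude with real exponents. The expected error corresponds to $\eta=1$.

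**Hypothesis 1.4.** *For every $m\ge1$ and all real $x_1,\dots,x_m$, there exist $\kappa\in(0,r_m)$ and $\eta>0$ such that, for each fixed $\mathbf k\in(0,\kappa)^{m+1}$,*
$$
\mathbb E_T\Big[\prod_{j=0}^m\Big|\zeta\Big(\frac12+it+\frac{2\pi ix_j}{\ell}\Big)\Big|^{2k_j}\Big]=\ell^{k^2}\Big(a(k)F(\mathbf k)+O(\ell^{-\eta})\Big).
$$
*The implied constant may depend on the shifts and on $\mathbf k$.*

We rescale the zeros around the random height by setting
$$
z_\rho=\frac{\ell}{2\pi}\Big(\gamma-t-i\big(\beta-\tfrac12\big)\Big),\qquad y_\rho=\operatorname{Re}z_\rho .
$$

**Theorem 1.5.** *Assume Hypothesis 1.4. Then the following hold as $T\to\infty$.*

1. *The point process $\{z_\rho\}$ on $\mathbb C$ converges in law to the sine process on the real axis.*
2. *For every $n\ge1$ and every continuous, compactly supported $f$ on $\mathbb R^n$,*
$$
\mathbb E_T\Big[\sum_{\rho_1,\dots,\rho_n}f(y_{\rho_1},\dots,y_{\rho_n})\Big]\longrightarrow\int_{\mathbb R^n}f(\mathbf y)\det_{1\le i,j\le n}\big[\mathsf K(y_i,y_j)\big]\,\mathrm d\mathbf y,
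$$
*where the sum is over distinct entries in the list of zeros.*
3. *We have $\mathcal N^*(T)=o(\mathcal N(T))$.*

### 1.3 The Keating–Snaith conjecture and simple zeros on the critical line

Our second result uses only the unshifted moments
$$
M_T(k)=\mathbb E_T\big[|\zeta(\tfrac12+it)|^{2k}\big].
$$
Keating and Snaith conjectured that $M_T(k)\sim a(k)g(k)\ell^{k^2}$ for $k>-\frac12$. A full expansion in powers of $1/\ell$ is predicted in [7], and is extended to non-integer $k$ and tested numerically in [8]. We assume that such an expansion exists, but prescribe only its first coefficient.

**Hypothesis 1.6.** *There exist $\kappa\in(0,1]$ and functions $c_0=ag,\ c_1,c_2,\dots$ on $(0,\kappa)$ such that, for each fixed $k\in(0,\kappa)$ and each $R\ge1$,*
$$
M_T(k)=\ell^{k^2}\Big(\sum_{r=0}^{R-1}c_r(k)\ell^{-r}+O_{k,R}(\ell^{-R})\Big).\tag{1}
$$

**Theorem 1.7.** *Assume one of the following.*

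(a) *Hypothesis 1.6 holds.*

(b) *The estimate $M_T(k)=\ell^{k^2}\big(a(k)g(k)+O(\ell^{-1})\big)$ holds uniformly on compact subsets of $(-\frac12,\frac12)$.*

*Then, for every $\varepsilon>0$,*
$$
\mathcal N^*(T)\ll T(\log T)^{9/10+\varepsilon},\qquad\sum_{0<\gamma\le T}\big|\beta-\tfrac12\big|\ll T(\log T)^{-1+\varepsilon}.
$$
*Suppose in addition, in case (a), that each $c_r$ with $r\ge1$ extends holomorphically to $\operatorname{Re}k>-\frac12$, with $c_r(0)=c_r'(0)=0$. Then both left-hand sides are $O_A(T(\log T)^{-A})$ for every $A$.*

For comparison, $\mathcal N(T)\sim\frac{T}{2\pi}\log T$, and Selberg's unconditional bound for the second sum is $O(T)$ [22].

The link between values and zeros in Theorem 1.7 is the following unconditional inequality. For $0<v\le1$, define
$$
\mathcal D_T(v)=\mathbb E_T\Big[\log\max\big(|\zeta(\tfrac12+it)|,v\big)\Big].
$$

**Proposition 1.8.** *There is an absolute constant $C$ with the following property. For large $T$, $0<v\le1$ and $0<\varepsilon<1$, the quantity $\Delta=\mathcal D_T(v)+C\ell/T$ satisfies*
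$$
\pi\sum_{T<\gamma\le2T}\big|\beta-\tfrac12\big|\le T\Delta,\qquad
\mathcal N^*(2T)-\mathcal N^*(T)\ll_\varepsilon T\ell\,\big(\ell^{1/5}v^{-2/5}\Delta^{4/5}\big)^{1-\varepsilon}.
$$

### 1.4 Ideas behind the proofs

A shifted moment is the average of a product of ratios of nearby values of $|\zeta|$, taken against the weight $|\zeta(\frac12+it)|^{2k}$. On the matrix side, a change of measure of this kind was used in [1] to compute joint moments from a limiting point process. For Theorem 1.5 we go from the moments to the point process, so we must remove the weight. A saving of a power of $\ell$ propagates from real to complex $k$. A contour integral then replaces the weight by a cutoff that is close to $1$ at typical heights. This identifies the law of the ratios, and hence that of the zeros.

For Theorem 1.7, the same method shows that $\mathcal D_T(v)$ is at most about $v\ell^{1/4}$ for a suitable small $v$. The first power of $v$ appears because the first pole of $g$ is at $k=-\frac12$. On the other hand, an exceptional zero contributes about $\sqrt v$, in units of the mean spacing. If it is at least that far from the line, Littlewood's lemma detects it. Otherwise it behaves like a double zero, so that $|\zeta|<v$ on an interval of about that length. Comparing the two estimates shows that exceptional zeros are rare.

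Quantitative forms of the Keating–Snaith conjecture were combined with Fourier inversion by Kowalski and Nikeghbali [16], in order to study the values of $\zeta$. Treating a pair of zeros off the line like a double zero is also central in [11].

## 2. Extrapolation in the moment exponent

We start with a form of the two constants theorem that allows pointwise hypotheses.

**Lemma 2.1.** *Let $D$ be an open rectangle, $I\subset D$ a compact real interval of positive length, and $K\subset D$ a compact set. There is $\omega=\omega(D,I,K)>0$ with the following property. Let $A,B\ge0$, and let $f_T$ be holomorphic on $D$. Suppose that $f_T\ll\ell^B$ uniformly on $D$, and that $f_T(w)=O_w(\ell^{-A})$ for each $w\in I$. Then $f_T\ll\ell^{B-\omega A}$ uniformly on $K$.*

*Proof.* We may assume that $A>0$. After dividing by a multiple of $\ell^B$, we may also assume that $B=0$ and $|f_T|\le1$. The closed sets
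$$
E_n=\{w\in I:\ |f_T(w)|\le n\ell^{-A}\text{ for all }T\ge n\}
$$
increase to $I$. Fix $n$ with $|E_n|\ge|I|/2$.

Let $\mathcal G$ be the Green function of $D$, and put
$$
C_0=\sup_{z\in D}\int_I\mathcal G(z,w)\,\mathrm dw,\qquad u(z)=\frac1{C_0}\int_{E_n}\mathcal G(z,w)\,\mathrm dw .
$$
The function $u$ is continuous, harmonic off $E_n$, at most $1$, and zero on $\partial D$. On $K$ it is at least $\omega=\frac{|I|}{2C_0}\inf_{K\times I}\mathcal G>0$. For large $T$, the maximum principle on $D\setminus E_n$ gives $\log|f_T|\le u\log(n\ell^{-A})$ throughout $D$, and the lemma follows. ∎

The next proposition is the device for removing the weight. Let $\mathsf G$ be a centred Gaussian variable of variance $\frac12\log\ell$. For $\delta>0$, set
$$
\Psi_T(y)=\mathbb P\big(y+\mathsf G>-2\delta\log\ell\big)=\frac1{2\pi i}\int_{\operatorname{Re}k=2\delta}e^{2ky}\,\ell^{k^2+4\delta k}\,\frac{\mathrm dk}k.\tag{2}
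$$

**Proposition 2.2.** *There is an absolute constant $\omega_0>0$ such that the following holds whenever $28\delta^2<\omega_0\eta$. Let $X_T\in\mathbb R$ and $W_T\ge0$ be random variables, and let $p$ be holomorphic near the disc $|k|\le8\delta$. Suppose that, for each $k\in[\delta,4\delta]$,*
$$
P_T(k):=\mathbb E\big[W_Te^{2kX_T}\big]=\ell^{k^2}\big(p(k)+O_k(\ell^{-\eta})\big).
$$
*Then $\mathbb E[W_T\Psi_T(X_T)]\to p(0)$.*

*Proof.* On the strip $\delta<\operatorname{Re}k<4\delta$, the function $P_T$ is holomorphic and satisfies
$$
|P_T(k)|\le P_T(\delta)+P_T(4\delta)\ll\ell^{16\delta^2}.
$$
Apply Lemma 2.1 to $f_T(w)=\ell^{-16\delta^2}\big(P_T(\delta w)-p(\delta w)\ell^{\delta^2w^2}\big)$, with
$$
D=\{1<\operatorname{Re}w<4,\ |\operatorname{Im}w|<6\},\qquad I=[2,3],\qquad K=[2-5i,2+5i].
$$
This gives an absolute constant $\omega_0$ such that
$$
P_T(k)=p(k)\ell^{k^2}+O\big(\ell^{16\delta^2-\omega_0\eta}\big)\qquad(k=2\delta+iy,\ |y|\le5\delta).\tag{3}
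$$

By (2) and Fubini's theorem,
$$
\mathbb E[W_T\Psi_T(X_T)]=\frac1{2\pi i}\int_{\operatorname{Re}k=2\delta}P_T(k)\,\ell^{k^2+4\delta k}\,\frac{\mathrm dk}k .
$$
On this line $|\ell^{k^2+4\delta k}|=\ell^{12\delta^2-y^2}$ and $|P_T(k)|\le P_T(2\delta)\ll\ell^{4\delta^2}$. So the range $|y|>5\delta$ contributes $O(\ell^{-9\delta^2})$. The error in (3) contributes $O(\ell^{28\delta^2-\omega_0\eta})$.

It remains to integrate $p(k)\ell^{2k^2+4\delta k}/k$ over the segment. We move the segment to $\operatorname{Re}k=-\delta$, crossing a pole with residue $p(0)$. The new vertical side contributes $O(\ell^{-2\delta^2})$, and the horizontal sides contribute $O(\ell^{-34\delta^2})$. ∎

When a full expansion is available, nothing is lost in passing to complex exponents.

**Proposition 2.3.** *Under Hypothesis 1.6, each $c_r$ extends holomorphically to the strip $0<\operatorname{Re}k<\kappa$, and (1) holds uniformly on compact subsets of this strip.*

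*Proof.* Write $\Phi(\ell,k)=\ell^{-k^2}M_T(k)$, where $T=e^\ell$. Let $K$ be a closed rectangle in the strip, symmetric about the real axis. Let $D\supset K$ be an open rectangle whose closure lies in the strip. Since $|M_T(k)|\le1+M_T(1)\ll\ell$ in the strip, we have $\Phi\ll\ell^B$ on $D$ for some $B=B(D)$. Let $\omega$ be given by Lemma 2.1, with $I=K\cap\mathbb R$.

Fix $r$, and let $R>r$. By invertibility of the Vandermonde matrix, there are $w_1,\dots,w_R$ with $\sum_jw_jj^{-n}=\mathbf 1_{n=r}$ for $0\le n<R$. For each real $k\in(0,\kappa)$, (1) gives
$$
H_\ell(k):=\ell^r\sum_{j=1}^Rw_j\Phi(j\ell,k)=c_r(k)+O_k(\ell^{r-R}).
$$
Lemma 2.1 then shows that $H_{2\ell}-H_\ell\ll\ell^{r+B-\omega(R-r)}$ on $K$. This is $O(1/\ell)$ if $R$ is large. Hence $H_{2^n}$ converges uniformly on $K$, and its limit extends $c_r$ holomorphically to the interior of $K$. Since $K$ is arbitrary, the first claim follows.

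Now apply Lemma 2.1 to $\Phi-\sum_{r<R'}c_r\ell^{-r}$. It shows that this function is $O(\ell^{B-\omega R'})$ on $K$. Taking $R'$ large in terms of $R$ gives (1) uniformly on $K$. ∎

## 3. Shifted moments of characteristic polynomials

We use two known results. The first is the model of Killip and Nenciu [14], written in terms of the relative Prüfer phases of Killip and Stoiciu [15]; see also [4].

Let $\alpha_0,\dots,\alpha_{N-1}$ be independent. For $j\le N-2$, let $\alpha_j$ have density $\frac{j+1}\pi(1-|z|^2)^j$ on the unit disc, and let $\alpha_{N-1}$ be uniform on the unit circle. Define $\varphi_0(\theta)=\theta$ and $\varphi_{j+1}(\theta)=\theta+\tau_j(\varphi_j(\theta))$ for $j\le N-2$, where
$$
\tau_j(\varphi)=\varphi-2\operatorname{Im}\log(1-\alpha_je^{i\varphi})+2\operatorname{Im}\log(1-\alpha_j).
$$
Then, as random functions of $\theta$,
$$
|\Lambda_N(e^{i\theta})|\stackrel{\mathrm d}{=}\prod_{j=0}^{N-1}\big|1-\alpha_je^{i\varphi_j(\theta)}\big|.\tag{4}
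$$
Each $\tau_j$ is increasing and fixes $0$, and $\mathbb E[\tau_j(\varphi)]=\varphi$ by rotation invariance.

The second result concerns the random entire function
$$
\mathsf f_N(z)=e^{-i\pi z}\,\frac{\Lambda_N(e^{2\pi iz/N})}{\Lambda_N(1)} .
$$
For real $k>-\frac12$, let $\mathbb E^{(k)}$ denote the average over Haar measure, weighted by $|\Lambda_N(1)|^{2k}$ and normalised. Under this measure, $\mathsf f_N$ converges in law for the topology of locally uniform convergence [18]. For $k=0$, the limit is a real entire function $\mathsf f$ whose zeros are simple and form the sine process [5].

*Proof of Proposition 1.3.* The main point is to bound $F_N$ on the polydisc, uniformly in $N$. Constants may depend on $m$ and on the shifts.

Put $\sigma_j=\mathbb E|\alpha_j|^2$. Then $\sigma_j=\frac1{j+2}$ for $j\le N-2$, $\sigma_{N-1}=1$, and $\mathbb E|\alpha_j|^4\le2\sigma_j^2$. For complex $|u|\le\frac14$ and $s\ge1$ we have $\binom us\ll s^{-3/4}$. Parseval's identity therefore gives
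$$
\mathbb E|1-\alpha_j|^{2u}=\sum_{s\ge0}\binom us^2\mathbb E|\alpha_j|^{2s}=1+u^2\sigma_j+O(\sigma_j^2).\tag{5}
$$

For $0\le n\le N$, define phases started at time $n$ by
$$
\varphi^{(n)}_j=0\quad(j<n),\qquad\varphi_n^{(n)}=\theta,\qquad\varphi^{(n)}_{j+1}=\theta+\tau_j(\varphi^{(n)}_j)\quad(j\ge n).
$$
With $\theta_l=2\pi x_l/N$, set
$$
A_n=\mathbb E\Big[\prod_{l=0}^m\prod_{j=0}^{N-1}\big|1-\alpha_je^{i\varphi_j^{(n)}(\theta_l)}\big|^{2k_l}\Big],\qquad\Pi_n=\prod_{j<n}\mathbb E|1-\alpha_j|^{2k}.
$$
By (4), $A_0=N^{k^2}F_N(\mathbf k)$, while $A_N=\Pi_N$. By (5), $|\Pi_n|\ll(n+1)^{\operatorname{Re}(k^2)}$.

We compare $A_n$ with $A_{n'}$, where $n<N$ and $n'=\min(2n+1,N)$. Write $q=N/(n+1)$. The factors with $j<n$ are the same in both averages and are independent of the others. Hence
$$
A_n-A_{n'}=\Pi_n\,\mathbb E\big[e^{U}-e^{U'}\big],\qquad U=2\sum_{l=0}^mk_l\sum_{j=n}^{N-1}\log\big|1-\alpha_je^{i\varphi_j^{(n)}(\theta_l)}\big|,
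$$
where $U'$ is the same sum with $\varphi^{(n')}$ in place of $\varphi^{(n)}$. Since $|k|\le\frac18$, we have $|\Pi_n|\ll|N^{k^2}|\,q^{1/64}$.

The phases at step $j$ are independent of $\alpha_j$. Apply Hölder's inequality over the $m+1$ shifts, then rotation invariance, and then (5) with $u=2(m+1)\operatorname{Re}k_l$. This gives
$$
\|e^U\|_2+\|e^{U'}\|_2\ll q^{1/32}.
$$

Next, since each $\tau_j$ is increasing and fixes $0$, the difference $\varphi_j^{(n)}(\theta)-\varphi_j^{(n')}(\theta)$ has the sign of $\theta$. Also $\mathbb E[\varphi_j^{(n)}(\theta)]=(j-n+1)_+\theta$. Therefore
$$
\mathbb E\big|\varphi_j^{(n)}(\theta_l)-\varphi_j^{(n')}(\theta_l)\big|\le(n'-n)|\theta_l|\ll1/q.
$$
For deterministic $\varphi$ and $\varphi'$, the variable $\log|1-\alpha_je^{i\varphi}|-\log|1-\alpha_je^{i\varphi'}|$ has mean zero and variance
$$
\frac12\sum_{s\ge1}\frac{\mathbb E|\alpha_j|^{2s}}{s^2}\big|e^{is\varphi}-e^{is\varphi'}\big|^2\ll\sigma_j|\varphi-\varphi'|.
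$$
Orthogonality of martingale differences now gives
$$
\|U-U'\|_2^2\ll q^{-1}\sum_{j\ge n}\sigma_j\ll q^{-1}\log(2q).
$$

Since $|e^U-e^{U'}|\le(|e^U|+|e^{U'}|)\,|U-U'|$, we conclude that
$$
|A_n-A_{n'}|\ll|N^{k^2}|\,q^{-1/4}.
$$
Summing over $n=0,1,3,7,\dots$ yields $|A_0|\ll|N^{k^2}|$. Thus the holomorphic functions $F_N$ are uniformly bounded on the polydisc.

Finally, let $\mathbf k$ be real and small, with $k_1,\dots,k_m>0$. Then
$$
F_N(\mathbf k)=F_N(k,0,\dots,0)\;\mathbb E^{(k)}\Big[\prod_{j=1}^m|\mathsf f_N(x_j)|^{2k_j}\Big].
$$
The first factor tends to $g(k)>0$ by [13]. The product in the second factor converges in law. Its second moment is bounded, by the bound on $F_N$ with $k_1,\dots,k_m$ doubled and $k$ unchanged. So $F_N$ converges on a nonempty open subset of $\mathbb R^{m+1}$, and Vitali's theorem completes the proof. ∎

The last step, with $k=0$, also gives the following. If $k_1,\dots,k_m>0$ and $k'=k_1+\dots+k_m<r_m/2$, then
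$$
F(-k',k_1,\dots,k_m)=\mathbb E\Big[\prod_{j=1}^m|\mathsf f(x_j)|^{2k_j}\Big].\tag{6}
$$

## 4. Proof of Theorem 1.5

We will use an unconditional bound of Tsang [24, Theorem 4]. With $S(t)=\frac1\pi\arg\zeta(\frac12+it)$, for each integer $n\ge1$ and for $0<h<1$,
$$
\mathbb E_T\big[(S(t+h)-S(t))^{2n}\big]\ll_n\log^n(2+h\ell).
$$
Together with the Riemann–von Mangoldt formula, this gives, for fixed $A>0$,
$$
\mathbb E_T\Big[\big(\mathcal N(t+A/\ell)-\mathcal N(t-A/\ell)\big)^{2n}\Big]\ll_{A,n}1.\tag{7}
$$

We first identify the limiting law of the ratios.

**Lemma 4.1.** *Assume Hypothesis 1.4, and let*
$$
Y_T(x)=\log\Big|\frac{\zeta(\frac12+it+2\pi ix/\ell)}{\zeta(\frac12+it)}\Big|,\qquad x\in\mathbb R.
$$
*Then the finite-dimensional distributions of $Y_T$ converge to those of $\log|\mathsf f|$.*

*Proof.* Fix $x_1,\dots,x_m$, and choose $\delta>0$ with $9\delta<\kappa$ and $28\delta^2<\omega_0\eta$. Let $k_1,\dots,k_m>0$ have sum $k'<\delta$. Set
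$$
X_T=\log|\zeta(\tfrac12+it)|,\qquad W_T=\exp\Big(2\sum_{j=1}^mk_jY_T(x_j)\Big),\qquad p(k)=a(k)F(k-k',k_1,\dots,k_m).
$$
By Proposition 1.3, $p$ is holomorphic near $|k|\le8\delta$. For $k\in[\delta,4\delta]$, Hypothesis 1.4 with $k_0=k-k'>0$ is the assumption of Proposition 2.2. Using $a(0)=1$ and (6), we obtain
$$
\mathbb E_T[W_T\Psi_T(X_T)]\longrightarrow\mathbb E\Big[\prod_{j=1}^m|\mathsf f(x_j)|^{2k_j}\Big].\tag{8}
$$

Let $\nu_T$ be the law of $(Y_T(x_j))_{j=1}^m$. Let $\mu_T\le\nu_T$ be the measure obtained by inserting the weight $\Psi_T(X_T)\in[0,1]$. Let $\mu$ be the law of $(\log|\mathsf f(x_j)|)_{j=1}^m$, which is a probability measure on $\mathbb R^m$.

By (8), the Laplace transforms of $\mu_T$ converge to that of $\mu$ on a nonempty open set. Tilt these measures at a point of that set and apply the continuity theorem for moment generating functions. This shows that $\mu_T\to\mu$ vaguely. Since $\mu$ has mass $1$, the mass of $\nu_T-\mu_T$ tends to $0$. Hence $\nu_T\to\mu$ weakly. ∎

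*Proof of Theorem 1.5.* Let $\Xi(w)=\xi(\frac12+iw)$ be Riemann's function, and put
$$
\xi_T(z)=\frac{\Xi(t+2\pi z/\ell)}{\Xi(t)}.
$$
This is a real entire function of order one, with zeros $z_\rho$. By Stirling's formula, $\log|\xi_T(x)|=Y_T(x)+o(1)$ for each fixed real $x$.

We first show that $\xi_T$ is tight. Hadamard's factorisation and the inequality $|(1-w)e^w|\le e^{|w|^2/2}$ give
$$
\log|\xi_T(z)|\le b_T\operatorname{Re}z+\tfrac12Q_T|z|^2,\qquad b_T=\xi_T'(0)\in\mathbb R,\qquad Q_T=\sum_\rho|z_\rho|^{-2}.\tag{9}
$$
The bound $\mathcal N(u+1)-\mathcal N(u)\ll\log(u+2)$ implies that
$$
\mathbb E_T\Big[\sum_\rho\frac1{1+y_\rho^2}\Big]\ll1,\qquad\mathbb P\big(\min_\rho|y_\rho|<\varepsilon\big)\ll\varepsilon\quad(0<\varepsilon<1).
$$
Hence $Q_T$ is tight. Taking $z=\pm1$ in (9) gives
$$
|b_T|\le\tfrac12Q_T+\big|\log|\xi_T(1)|\big|+\big|\log|\xi_T(-1)|\big|,
$$
so $b_T$ is tight by Lemma 4.1. By (9) and Montel's theorem, $\xi_T$ is tight in the space of entire functions.

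The law of a random entire function is determined by its finite-dimensional distributions at real points. At such points, $\xi_T^2=|\xi_T|^2$ and $\mathsf f^2=|\mathsf f|^2$. Lemma 4.1 therefore shows that $\xi_T^2\to\mathsf f^2$ in law. Part (1) follows from Hurwitz's theorem.

For part (2), we must check that zeros with large $|\operatorname{Im}z_\rho|$ do not contribute. For fixed $A>0$, the Riemann–von Mangoldt formula gives
$$
\mathbb E_T\big[\#\{\rho:|y_\rho|<A\}\big]\longrightarrow2A .
$$
By part (1) and Fatou's lemma,
$$
\liminf_{T\to\infty}\mathbb E_T\big[\#\{\rho:|y_\rho|<A,\ |\operatorname{Im}z_\rho|<1\}\big]\ge2A .
$$
So the expected number of zeros with $|y_\rho|<A$ and $|\operatorname{Im}z_\rho|\ge1$ tends to $0$. Thus $\{y_\rho\}$ converges in law to the sine process. The sums in part (2) are uniformly integrable by (7), so their expectations converge.

Finally, every exceptional zero shares its ordinate with another entry in the list of zeros. Take $n=2$ in part (2), with $f\ge0$ equal to $1$ on the segment $\{(y,y):0\le y\le1\}$. We get
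$$
\limsup_{T\to\infty}\frac{2\pi}{T\ell}\big(\mathcal N^*(2T)-\mathcal N^*(T)\big)\le\int_{\mathbb R^2}f.
$$
The right-hand side can be made arbitrarily small. Summing over dyadic intervals proves part (3). ∎

## 5. Proofs of Proposition 1.8 and Theorem 1.7

We need two classical unconditional facts. The first is Littlewood's formula [23, §§9.9 and 9.15], combined with the symmetry of the zeros:
$$
\int_T^{2T}\log|\zeta(\tfrac12+it)|\,\mathrm dt=\pi\sum_{T<\gamma\le2T}\big|\beta-\tfrac12\big|+O(\ell).\tag{10}
$$
The second follows from [23, Theorem 7.2(A)] and the functional equation:
$$
\int_{T-1}^{2T+1}|\zeta(\sigma+it)|^2\,\mathrm dt\ll T\ell\qquad\text{uniformly for }|\sigma-\tfrac12|\le4/\ell.\tag{11}
$$

*Proof of Proposition 1.8.* Divide $(T,2T]$ into $J=\lceil T\ell\rceil$ intervals $I_j=(t_j-h,t_j]$ of length $h=T/J$. Set
$$
\mathcal C_j=\pi\sum_{\gamma\in I_j}\big|\beta-\tfrac12\big|+\int_{I_j}\log^+\frac v{|\zeta(\frac12+it)|}\,\mathrm dt\ \ge0 .
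$$
Since $\log\max(y,v)=\log y+\log^+(v/y)$, formula (10) gives
$$
\sum_{j=1}^J\mathcal C_j\le T\Delta\tag{12}
$$
for a suitable absolute constant $C$. This proves the first inequality.

Let $s_j=\frac12+it_j$ and $V_j=1+\max_{|s-s_j|\le3h}|\zeta(s)|$. By subharmonicity, $V_j^2$ is at most a constant times $1+h^{-2}\iint_{|s-s_j|\le4h}|\zeta|^2$. These discs have bounded overlap, so (11) gives
$$
\sum_{j=1}^JV_j^2\ll J\ell.\tag{13}
$$

Let $\mathcal B$ be the set of $j$ for which $I_j$ contains the ordinate of an exceptional zero. We claim that
$$
\mathcal C_j\gg h\sqrt{v/V_j}\qquad(j\in\mathcal B).\tag{14}
$$
Let $\rho$ be such a zero, and put $\rho'=1-\bar\rho$ and $u=\frac12\sqrt{v/V_j}\le\frac12$. If $|\beta-\frac12|\ge uh$, then (14) is immediate.

Otherwise, $\rho$ and $\rho'$ lie within $2h$ of $s_j$. Whether $\rho$ is multiple or off the line, the function $\zeta(s)/((s-\rho)(s-\rho'))$ is holomorphic on the disc $|s-s_j|\le3h$. On the boundary of this disc its modulus is at most $V_j/h^2$. By the maximum principle, for $t\in I_j$ with $|t-\gamma|\le uh$,
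$$
|\zeta(\tfrac12+it)|\le\frac{V_j}{h^2}\Big((t-\gamma)^2+\big(\beta-\tfrac12\big)^2\Big)\le2u^2V_j=\frac v2 .
$$
These $t$ form a set of length at least $uh$. So $\mathcal C_j\ge uh\log2$, which proves (14).

By (12) and (14), $\sum_{j\in\mathcal B}V_j^{-1/2}\ll Jv^{-1/2}\Delta$. Hölder's inequality and (13) now give
$$
|\mathcal B|\le\Big(\sum_{j\in\mathcal B}V_j^{-1/2}\Big)^{4/5}\Big(\sum_{j=1}^JV_j^2\Big)^{1/5}\ll J\,\ell^{1/5}v^{-2/5}\Delta^{4/5}.
$$

Let $n_j$ be the number of zeros with ordinate in $I_j$. For $t\in I_j$ we have $I_j\subset(t-1/\ell,t+1/\ell]$. Hence (7) gives $\sum_jn_j^{2n}\ll_nJ$ for every integer $n\ge1$. Choosing $n$ with $1/(2n)\le\varepsilon$ and applying Hölder's inequality again, we obtain
$$
\mathcal N^*(2T)-\mathcal N^*(T)\le\sum_{j\in\mathcal B}n_j\ll_\varepsilon J\big(|\mathcal B|/J\big)^{1-\varepsilon}.
$$
This is the second inequality. ∎

It remains to bound $\mathcal D_T$ in terms of the moments.

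**Proposition 5.1.** *Fix $b,\varepsilon>0$. Under assumption (a) or (b) of Theorem 1.7, there is a constant $C'$ such that, for large $T$,*
$$
\mathcal D_T(\ell^{-b})\le C'\ell^{\varepsilon}\big(\ell^{1/4-b}+\ell^{-R}\big)\tag{15}
$$
*with $R=1$. Under the additional assumption on the $c_r$ in Theorem 1.7, this holds for every fixed $R$.*

*Proof.* Write $X=\log|\zeta(\frac12+it)|$ and $v=\ell^{-b}$. Let $\delta>0$ be small in terms of $b$, $\varepsilon$ and, in case (a), $\kappa$.

*Case (a).* Let $\mathsf G'$ be an independent centred Gaussian variable of variance $\frac\delta2\log\ell$. By Jensen's inequality,
$$
\mathcal D_T(v)=\log v+\mathbb E_T\big[(X-\log v)_+\big]\le\log v+\mathbb E\big[(X+\mathsf G'-\log v)_+\big].
$$
Since $y_+=\frac1{2\pi i}\int_{\operatorname{Re}k=\delta}e^{2ky}\frac{\mathrm dk}{2k^2}$, Fubini's theorem gives
$$
\mathcal D_T(v)\le\log v+\frac1{2\pi i}\int_{\operatorname{Re}k=\delta}M_T(k)\,\ell^{\delta k^2+2bk}\,\frac{\mathrm dk}{2k^2}.\tag{16}
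$$

On this line $M_T(k)\ll\ell$. So for a sufficiently large constant $Y$, the range $|\operatorname{Im}k|>Y$ contributes $O(\ell^{-R})$. On the remaining segment, Proposition 2.3 allows us to replace $M_T(k)$ by $\sum_{r<R}c_r(k)\ell^{k^2-r}$. The resulting error is $O(\ell^{\delta^2+\delta^3+2b\delta-R})=O(\ell^{\varepsilon-R})$.

Each $c_r$ that occurs is holomorphic for $\operatorname{Re}k>-\frac12$; when $R=1$, only $c_0=ag$ occurs. We move the segment to $\operatorname{Re}k=-\frac12+\delta$. The horizontal sides contribute $O(\ell^{-R})$ if $Y$ is large enough. The new vertical side contributes
$$
O\big(\ell^{(1+\delta)/4-b+2b\delta}\big)=O\big(\ell^{1/4-b+\varepsilon}\big).
$$
The residue at $k=0$ is
$$
\sum_{r<R}\ell^{-r}\Big(\tfrac12c_r'(0)+c_r(0)\,b\log\ell\Big)=b\log\ell=-\log v .
$$
This cancels the first term in (16), and (15) follows.

*Case (b).* We have $\mathcal D_T(v)=\mathbb E_T[X]+\mathbb E_T[\log^+(ve^{-X})]$. The second term is
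$$
\ll v^{1-2\delta}M_T\big(-\tfrac12+\delta\big)\ll\ell^{1/4-b+\varepsilon}.
$$

For the first term, let $f_T(k)=M_T(k)-a(k)g(k)\ell^{k^2}$, so that $f_T'(0)=2\mathbb E_T[X]$. This function is holomorphic and $O(\ell^{\delta^2})$ on the disc $|k|<\delta$, and it is $O(\ell^{\delta^2-1})$ on the real diameter. In either half-disc, the diameter has harmonic measure $1-O(\delta)$ as seen from a point with $|k|=\delta^2$. By the two constants theorem, $f_T\ll\ell^{-1+O(\delta)}$ on the circle $|k|=\delta^2$. Cauchy's estimate then gives $\mathbb E_T[X]\ll\ell^{-1+\varepsilon}$. ∎

*Proof of Theorem 1.7.* Take $v=\ell^{-5/4}$. Proposition 5.1 gives $\Delta\ll\ell^{-1+\varepsilon}$, and so
$$
\ell^{1/5}v^{-2/5}\Delta^{4/5}\ll\ell^{1/5+1/2-4/5+\varepsilon}=\ell^{-1/10+\varepsilon}.
$$
Proposition 1.8 now gives both stated bounds for the zeros with $T<\gamma\le2T$, after renaming $\varepsilon$.

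Under the additional assumption on the $c_r$, take $v=\ell^{-b}$ with $b$ large, and take $R\ge b$. Then
$$
\Delta\ll\ell^{1/4-b+\varepsilon},\qquad\ell^{1/5}v^{-2/5}\Delta^{4/5}\ll\ell^{2/5-2b/5+\varepsilon}.
$$
Both are smaller than any prescribed power of $1/\ell$ once $b$ is large enough. In all cases, summing over dyadic intervals completes the proof. ∎
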